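\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Tr}{\operatorname{Tr}}

\title{Unbounded broadcast rate with bounded Lov\'asz number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

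\begin{abstract}
We prove that the broadcast rate of a graph, which is the optimal rate of an index code when nonlinear codes and arbitrarily large alphabets are allowed, is not bounded by any function of the independence number, or even of the Lov\'asz number.
There are $N$-vertex graphs with independence number $2$ and broadcast rate at least $N^c$.
For every $\eta>0$, there are also $N$-vertex graphs with Lov\'asz number at most $2+\eta$ and broadcast rate of order $\log N$.
Both results follow from a Frankl--R\"odl theorem for arbitrary monotone submodular functions on the Boolean cube, whose bound for one forbidden distance has the optimal order of magnitude.

The same theorem gives a set of integers which is not a van der Corput set, but along which recurrence holds in every tracial von Neumann dynamical system.
\end{abstract}

\section{Introduction}\label{sec:introduction}

All graphs are finite, simple and undirected, and logarithms are taken to base $2$.
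We write $Q_n=\{0,1\}^n$ for the Boolean cube and $\dist$ for Hamming distance.
For $D\subseteq\{1,\dots,n\}$ and $x\in Q_n$, we put
\[
 S_D(x)=\{y\in Q_n:\dist(x,y)\in D\}.
\]
This paper compares the following parameters.

\begin{definition}\label{def:parameters}
Let $G$ be a graph with vertex set $V$.
\begin{enumerate}
 \item Let $\Sigma$ and $\Lambda$ be finite sets with $|\Sigma|\ge2$.
 A map $\mathcal E:\Sigma^V\to\Lambda$ is an \textbf{index code} for $G$ if, for each $x\in V$, the coordinate $M_x$ of $M\in\Sigma^V$ is a function of $\mathcal E(M)$ and of the coordinates $M_y$ with $y$ adjacent to $x$.

 \item The \textbf{broadcast rate} $\beta(G)$ is the infimum of $\log|\Lambda|/\log|\Sigma|$ over all index codes for $G$, on all alphabets.

 \item The \textbf{independence number} $\alpha(G)$ is the largest size of a set of pairwise nonadjacent vertices.

 \item The \textbf{Lov\'asz number} $\vartheta(G)$ is the minimum of $\max_x\langle h,v_x\rangle^{-2}$ over real unit vectors $h$ and $(v_x)_{x\in V}$ such that $v_x\perp v_y$ whenever $x$ and $y$ are distinct and nonadjacent.
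\end{enumerate}
\end{definition}

Index coding was introduced by Birk and Kol \cite{BirkKol} and developed by Bar-Yossef, Birk, Jayram and Kol \cite{BBJK}.
The rate $\beta$ was studied by Alon, Hassidim, Lubetzky, Stav and Weinstein \cite{AHLSW} and by Blasiak, Kleinberg and Lubetzky \cite{BKL11,BKL13}.
Both $\beta(G)$ and $\vartheta(G)$ lie between $\alpha(G)$ and the fractional clique cover number of $G$ \cite{BKL13,Lovasz}, and a basic problem in the subject is to understand how far $\beta$ can be from $\alpha$.
Blasiak, Kleinberg and Lubetzky used entropy inequalities to show that $\beta(C_5)=5/2$, and took lexicographic powers to obtain $N$-vertex graphs with $\beta/\alpha\approx N^{0.139}$.
In these graphs $\alpha$ and $\vartheta$ are themselves powers of $N$, so they leave the qualitative form of the problem undecided.\footnote{We do not know of a source that states Question~\ref{q:main} in exactly this form, nor of an earlier answer to either part.}

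\begin{question}\label{q:main}
Is $\beta(G)$ bounded by a function of $\alpha(G)$?
Is it at least bounded by a function of $\vartheta(G)$?
\end{question}

Negative answers are known for restricted classes of codes.
Over a fixed alphabet, a short index code yields a clique cover of bounded size, as Langberg and Sprintson showed \cite{LangbergSprintson}, but their bound deteriorates as the alphabet grows.
For scalar linear codes over various prime fields, Haviv \cite{Haviv} constructed graphs with bounded $\vartheta$ that require polynomial length.
Such a lower bound says little about $\beta$, since Lubetzky and Stav \cite{LubetzkyStav} showed that linear codes over a given field can be longer than optimal codes by a factor $N^{1-o(1)}$.
Our main result answers both parts of Question~\ref{q:main} with no restriction on the code.

\begin{theorem}\label{thm:main}
In each of the following cases, for every sufficiently large power of two $N$ there is an $N$-vertex graph $G$ with $\alpha(G)=2$ that satisfies the stated bounds.
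The constants $c_\eta$, $c_u$, $C_u$ and $c$ are positive and depend only on their subscripts.
\begin{enumerate}[label=\textup{(\roman*)}]
 \item Given $\eta>0$: $\ \vartheta(G)\le2+\eta$ and $\beta(G)\ge c_\eta\log N$.
 \item Given $u\in\N$: $\ \vartheta(G)\le C_u$ and $\beta(G)\ge c_u(\log N)^u$.
 \item $\beta(G)\ge N^c$.
\end{enumerate}
\end{theorem}

The threshold in (i) is sharp, because $\vartheta(G)\le2$ implies $\beta(G)\le2$.

Our graphs are complements of distance graphs on the cube.
The Frankl--R\"odl theorem \cite{FranklRodl} says that a subset of $Q_n$ avoiding one even distance $d\in[\varepsilon n,(1-\varepsilon)n]$ has exponentially small density.
When $d/n$ is bounded away from $1/2$ from above, semidefinite bounds do not detect this.
Kleinberg and Goemans \cite{KleinbergGoemans} used this contrast to prove an integrality gap for vertex cover, and Farhangi \cite{Farhangi} used it to separate recurrence properties of sets of integers.
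To apply it to nonlinear codes we need a version of the Frankl--R\"odl theorem for entropy in place of density, and we prove one that uses only submodularity.

A \textbf{polymatroid} on a set $V$ is a real function $f$ on the finite subsets of $V$ which is nondecreasing, has $f(\emptyset)=0$, and satisfies
\[
 f(X\cup Y)+f(X\cap Y)\le f(X)+f(Y).
\]
We write $f(X\mid Y)=f(X\cup Y)-f(Y)$, and we abbreviate $\{x\}$ to $x$.

\begin{theorem}[submodular Frankl--R\"odl theorem]\label{thm:FR}
Let $0<\varepsilon<1/2$.
For a polymatroid $f$ on $Q_n$, put
\[
 \mathfrak m_D(f)=2^{-n}\sum_{x\in Q_n}f\bigl(x\mid S_D(x)\bigr).
\]
The following statements hold for all sufficiently large $n$.
\begin{enumerate}[label=\textup{(\roman*)}]
 \item If $d$ is even and $\varepsilon n\le d\le(1-\varepsilon)n$, then $\mathfrak m_{\{d\}}(f)\le C_\varepsilon n^{-1}f(Q_n)$ for every $f$.
 \item For each fixed $u\in\N$ there is a nonempty set of integers $D\subseteq[(1-\varepsilon)n,n]$ with $|D|\le C_{\varepsilon,u}$ such that $\mathfrak m_D(f)\le C_{\varepsilon,u}n^{-u}f(Q_n)$ for every $f$.
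 \item If $D=\Z\cap[(1-\varepsilon)n,n]$, then $\mathfrak m_D(f)\le2^{-c_\varepsilon n}f(Q_n)$ for every $f$, where $c_\varepsilon>0$.
\end{enumerate}
\end{theorem}

If $A\subseteq Q_n=\F_2^n$ avoids the distances in $D$ and $f(X)=2^{-n}|A+X|$, then $\mathfrak m_D(f)$ is the density of $A$.
For these particular polymatroids, part (i) is much weaker than the original theorem.
For general polymatroids, the order $n^{-1}$ is best possible.

The proof begins with the chain-rule argument behind the inequality $\beta\ge\alpha$ \cite{BBJK}, and with the polymatroid approach to index coding of \cite{BKL13}.
We apply this argument a bounded number of times, to sets of vertices instead of single vertices.
The successive steps imitate a counterflow heat exchanger (see \cite{MishchenkoPshenichka}), and they carry a vertex to a set lying close to its antipode.
The exact distances are then controlled by quadratic forms of Gold type \cite{Gold} and by Hadamard matrices.
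In the last step we split a distance into a bounded number of parts indexed by primes, a device also used by Keevash and Long \cite{KeevashLong}.

Our second application concerns recurrence.
A set $R\subseteq\N$ is a \textbf{van der Corput set} if every probability measure on $\R/\Z$ whose Fourier coefficients vanish on $R$ has no atom at zero.
Answering a question of Ruzsa, Bourgain \cite{Bourgain} constructed a set of measurable recurrence which is not a van der Corput set, and his result was sharpened by Mountakis \cite{Mountakis} and Farhangi \cite{Farhangi}.
We show that even noncommutative recurrence does not imply the van der Corput property.

\begin{theorem}\label{thm:tracial}
There is a set $R\subseteq\N$ which is not a van der Corput set and has the following property.
If $\mathcal M$ is a von Neumann algebra with a faithful normal tracial state $\tau$, if $\Theta$ is a $\tau$-preserving automorphism of $\mathcal M$, and if $a\in\mathcal M$ is positive and nonzero, then $\tau(a\,\Theta^r(a))>0$ for some $r\in R$.
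\end{theorem}

Theorem~\ref{thm:main} settles Question~\ref{q:main}, but it does not determine the largest possible ratio $\beta/\alpha$.
The exponent $c$ in part (iii) is small, and we do not claim that it improves the exponent $0.139$.
What is new is that $\alpha$, and in parts (i) and (ii) also $\vartheta$, stays bounded.

\medskip
\noindent\textbf{Organization of the paper.}
Section~\ref{sec:exchange} introduces the exchange network and proves Theorem~\ref{thm:FR}(iii).
Section~\ref{sec:exact} proves parts (i) and (ii).
In Section~\ref{sec:index} we deduce Theorem~\ref{thm:main} and verify the sharpness statements.
Section~\ref{sec:tracial} contains the proof of Theorem~\ref{thm:tracial}, and Section~\ref{sec:questions} lists some questions.
Two facts of a classical nature, on quadratic character sums and on equidistant codes, are proved in Appendix~\ref{app:classical}.

\section{The exchange network and an interval of distances}\label{sec:exchange}

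By submodularity and monotonicity, $f(X\mid Y)$ is nondecreasing and subadditive in $X$, and nonincreasing in $Y$.
Hence, for all finite sets $X,Y,Z$,
\begin{equation}\label{eq:triangle}
 f(X\mid Y)\le f(X\cup Z\mid Y)
 =f(X\mid Y\cup Z)+f(Z\mid Y)
 \le f(X\mid Z)+f(Z\mid Y).
\end{equation}
Theorem~\ref{thm:FR} is trivial if $f(Q_n)=0$, so in this section and the next we normalize $f(Q_n)=1$.

\subsection{Averaging over isometries}

Let $\Gamma$ be the group of isometries of $Q_n$.
It contains the translations and the permutations of coordinates.
Given $f$, $D$ and a base vertex $o\in Q_n$, define
\[
 \rho(X)=\E_{\gamma\in\Gamma}\,f\bigl(\gamma X\mid\gamma S_D(o)\bigr)
 \qquad(X\subseteq Q_n).
\]
The function $\rho$ is nondecreasing and subadditive.
Since $\Gamma$ is transitive and $\gamma S_D(o)=S_D(\gamma o)$, we have
\begin{equation}\label{eq:endpoints}
 \rho(o)=\mathfrak m_D(f),
 \qquad
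 \rho(X)=0\quad\text{whenever }X\subseteq S_D(o).
\end{equation}
We will pass from $\{o\}$ to a subset of $S_D(o)$ by a bounded number of steps of the following kind.

\begin{lemma}\label{lem:step}
Let $X,Y\subseteq Q_n$ and $\gamma_1,\dots,\gamma_q\in\Gamma$.
If $\gamma_j^{-1}\gamma_iX\subseteq Y$ for all $i<j$, then
\[
 \rho(X)\le\frac1q+\rho(Y).
\]
\end{lemma}

\begin{proof}
Fix $\gamma\in\Gamma$, and put $X_j=\gamma\gamma_jX$ and $Z_j=\bigcup_{i<j}X_i$.
The hypothesis gives $Z_j\subseteq\gamma\gamma_jY$.
Writing $S=S_D(o)$, we obtain from \eqref{eq:triangle} that
\[
 f(\gamma\gamma_jX\mid\gamma\gamma_jS)
 \le f(X_j\mid Z_j)+f(\gamma\gamma_jY\mid\gamma\gamma_jS).
\]
The terms $f(X_j\mid Z_j)=f(Z_{j+1})-f(Z_j)$ sum to at most $f(Q_n)=1$.
When $\gamma$ is uniform in $\Gamma$, so is each $\gamma\gamma_j$.
Summing over $j$ and averaging over $\gamma$ therefore gives $q\rho(X)\le1+q\rho(Y)$.
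\end{proof}

\subsection{The exchange network}

Fix $0<\varepsilon<1/2$, and set
\[
 k=\lceil144/\varepsilon^2\rceil,\qquad T=k^2.
\]
A \emph{cell} consists of $2k$ positions $\mathsf a_1,\dots,\mathsf a_k,\mathsf b_1,\dots,\mathsf b_k$.
Its \emph{initial word} has a $0$ at every $\mathsf a_i$ and a $1$ at every $\mathsf b_j$.
List the $T$ transpositions $(\mathsf a_i\ \mathsf b_j)$ in lexicographic order of $(i,j)$.
Given $\xi\in\F_2^T$, go through the list and apply the $t$th transposition to the current word if and only if $\xi_t=1$.
Let $\varphi(\xi)$ be the Hamming distance between the final word and the initial word.
It is twice the number of zeros that end on $\mathsf b$-positions, so it is an even integer in $[0,2k]$.
Put
\[
 \theta=\frac1{2k}\,\E_{\xi\in\F_2^T}\,\varphi(\xi).
\]

\begin{lemma}\label{lem:exchange}
We have $1-\varepsilon/4\le\theta\le1$.
\end{lemma}

\begin{proof}
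Take $\xi$ uniformly at random and follow the zero that starts at $\mathsf a_i$.
The first transposition that can move it is the one indexed by $(i,1)$.
Suppose that it occupies $\mathsf a_{i'}$ or $\mathsf b_j$ when the transposition $(i',j)$ is reached.
Afterwards it occupies each of these two positions with probability $1/2$, independently of the past.
From $\mathsf a_{i'}$ it next meets the transposition $(i',j+1)$, and from $\mathsf b_j$ it next meets $(i'+1,j)$.
It stays where it is for good once an index exceeds $k$.

Thus this zero ends on an $\mathsf a$-position exactly when a sequence of fair coin tosses produces $k$ heads before it produces $k-i+1$ tails.
In that case there are at least $k$ heads among the first $2k-i$ tosses.
The number of heads among those tosses has mean $k-i/2$ and variance at most $k/2$.
By Chebyshev's inequality, the event has probability at most $2k/i^2$.
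The expected number of zeros that end on $\mathsf a$-positions is therefore at most
\[
 \sum_{i=1}^k\min\{1,2k/i^2\}
 \le\int_0^\infty\min\{1,2k/t^2\}\,dt=2\sqrt{2k}<3\sqrt k.
\]
Hence $\theta\ge1-3/\sqrt k\ge1-\varepsilon/4$.
The upper bound follows from $\varphi\le2k$.
\end{proof}

\subsection{Running many cells in parallel}

Let $I$ be a finite set with $2k|I|\le n$.
Divide the first $2k|I|$ coordinates of $Q_n$ into cells indexed by $I$.
We choose the base vertex $o$ to carry the initial word in every cell, and to vanish on the remaining coordinates.

\begin{proposition}\label{prop:parallel}
Let $A\ne\{0\}$ be a finite vector space over $\F_2$, and let $L_1,\dots,L_T:A\to\F_2^I$ be linear maps.
There is a nonempty set $X\subseteq Q_n$, independent of $f$ and $D$, with the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
 \item Every $x\in X$ vanishes outside the cells.
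 \item For every $x\in X$ there are nonzero $a_1,\dots,a_T\in A$ such that
 \begin{equation}\label{eq:distance}
  \dist(o,x)=\sum_{g\in I}\varphi\bigl((L_1a_1)_g,\dots,(L_Ta_T)_g\bigr).
 \end{equation}
 \item $\mathfrak m_D(f)\le T/|A|+\rho(X)$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $a\in A$, let $\pi_{t,a}\in\Gamma$ apply the $t$th transposition in each cell $g$ with $(L_ta)_g=1$ and fix all other coordinates.
Linearity of $L_t$ gives $\pi_{t,a}^{-1}\pi_{t,a'}=\pi_{t,a+a'}$.
Define
\[
 X_0=\{o\},\qquad X_t=\bigcup_{a\in A\setminus\{0\}}\pi_{t,a}X_{t-1},\qquad X=X_T.
\]
Properties (a) and (b) hold by construction.
Lemma~\ref{lem:step}, applied to the family $(\pi_{t,a})_{a\in A}$, gives $\rho(X_{t-1})\le|A|^{-1}+\rho(X_t)$.
Summing over $t$ and using \eqref{eq:endpoints} proves (c).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:FR}(iii)]
Take $|I|=m=\lfloor n/(2k)\rfloor$ and $A=\F_2^r$, where $r=\lfloor\varepsilon^2m/(16T)\rfloor$.
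For large $n$ we have $r\ge1$.
Choose the linear maps $L_1,\dots,L_T$ independently and uniformly at random.

For fixed nonzero $a_1,\dots,a_T$, the $Tm$ bits $(L_ta_t)_g$ are independent and uniform.
The sum in \eqref{eq:distance} then has $m$ independent terms with values in $[0,2k]$ and mean $2k\theta$.
By Hoeffding's inequality, it is less than $2km(\theta-\varepsilon/4)$ with probability at most $\exp(-\varepsilon^2m/8)$.
There are at most $2^{rT}\le2^{\varepsilon^2m/16}$ choices of $(a_1,\dots,a_T)$.
We can therefore choose the maps so that every $x\in X$ satisfies
\[
 \dist(o,x)\ge2km(\theta-\varepsilon/4)\ge(n-2k)(1-\varepsilon/2)\ge(1-\varepsilon)n,
\]
where the last inequality holds for large $n$.
Thus $X\subseteq S_D(o)$, and Proposition~\ref{prop:parallel}(c) gives $\mathfrak m_D(f)\le T2^{-r}$.
Since $r$ grows linearly with $n$, this proves the claim.
\end{proof}

\section{Prescribing the distances exactly}\label{sec:exact}

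Random linear maps control the distances \eqref{eq:distance} only approximately.
We now replace them by algebraic ones, for which these distances take boundedly many values.

\subsection{Boundedly many distances}

For large $n$, let $m=2^r$ be the power of two satisfying
\begin{equation}\label{eq:choice-of-m}
 \frac{\varepsilon n}{16}<2km\le\frac{\varepsilon n}{8}.
\end{equation}

\begin{proposition}\label{prop:few}
Let $u\in\N$, and let $\ell\le n$ be a positive multiple of $2km$.
There are a base vertex $o$ and a nonempty set $X\subseteq Q_n$, independent of $f$ and $D$, with the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
 \item The vertex $o$ and all elements of $X$ vanish outside the first $\ell$ coordinates.
 \item As $x$ ranges over $X$, the distance $\dist(o,x)$ takes at most $K=K(\varepsilon,u)$ values.
 Each of them is even and equal to $\theta\ell+O_{\varepsilon,u}(\sqrt n)$.
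 \item $\mathfrak m_D(f)\le Tm^{-u}+\rho(X)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $\ell=2kmb$, so that $b\le16/\varepsilon$ by \eqref{eq:choice-of-m}.
Let $\F_m$ be the field with $m$ elements and let $\Tr:\F_m\to\F_2$ be its trace.
We apply Proposition~\ref{prop:parallel} with $I=\F_m\times\{1,\dots,b\}$, $A=\F_m^u$, and
\[
 (L_ta)_{(g,j)}=\Tr\Bigl(\sum_{i=1}^ua(i)\,g^{\,2^{(t-1)u+i}+1}\Bigr),
 \qquad a=(a(1),\dots,a(u)).
\]
This gives (a) and (c), and the distances are even because $\varphi$ takes even values.

For the rest of (b), expand
$\varphi(\xi)=\sum_{J\subseteq\{1,\dots,T\}}\widehat\varphi(J)(-1)^{\sum_{t\in J}\xi_t}$.
Here $\widehat\varphi(\emptyset)=2k\theta$ and $|\widehat\varphi(J)|\le2k$.
Equation~\eqref{eq:distance} becomes
\[
 \dist(o,x)=\theta\ell+b\sum_{J\ne\emptyset}\widehat\varphi(J)W_J,
 \qquad
 W_J=\sum_{g\in\F_m}(-1)^{\sum_{t\in J}(L_ta_t)_{(g,1)}}.
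\]
Different values of $t$ use disjoint sets of indices $(t-1)u+i$, and every $a_t$ is nonzero.
Hence each $W_J$ with $J\ne\emptyset$ is a sum of the form treated in Lemma~\ref{lem:gold}, with $U=Tu$.
It therefore lies in a fixed set of $4Tu+3$ numbers, each of absolute value at most $2^{Tu}\sqrt m$.
This proves (b) with $K=(4Tu+3)^{2^T}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:FR}(ii)]
Let $\ell$ be the largest multiple of $2km$ that does not exceed $n$, so that $\ell\ge(1-\varepsilon/8)n$.
Take $o$ and $X$ from Proposition~\ref{prop:few}, and put $D=\{\dist(o,x):x\in X\}$.
Then $1\le|D|\le K$.
Since $\theta\ell\ge(1-\varepsilon/2)n$, we have $D\subseteq[(1-\varepsilon)n,n]$ for large $n$.
Finally, $X\subseteq S_D(o)$, so $\mathfrak m_D(f)\le Tm^{-u}=O_{\varepsilon,u}(n^{-u})$.
\end{proof}

\subsection{A single distance}

\begin{proof}[Proof of Theorem~\ref{thm:FR}(i)]
Let $D=\{d\}$ and
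\[
 \ell=2km\left(\left\lfloor\frac d{2km}\right\rfloor-1\right).
\]
By \eqref{eq:choice-of-m} and $d\ge\varepsilon n$, this is a positive multiple of $2km$, and
\[
 \frac{\varepsilon n}{16}<d-\ell<\frac{\varepsilon n}4.
\]
Take $o$ and $X$ from Proposition~\ref{prop:few} with $u=1$.
Partition $X$ into at most $K$ nonempty classes $X^{(w)}=\{x\in X:\dist(o,x)=w\}$.
We move each class into $S_D(o)$ using the coordinates outside the cells.

Fix a class and put $\Delta=d-w$, which is even.
By Proposition~\ref{prop:few}(b),
\[
 \Delta=(d-\ell)+(1-\theta)\ell+O_\varepsilon(\sqrt n).
\]
Together with Lemma~\ref{lem:exchange}, this shows that for large $n$ we have $\Delta\ge\varepsilon n/20$ and
\begin{align*}
 \ell+2\Delta
 &=d+(d-\ell)+2(1-\theta)\ell+O_\varepsilon(\sqrt n)\\
 &\le(1-\varepsilon)n+\frac{\varepsilon n}4+\frac{\varepsilon n}2+O_\varepsilon(\sqrt n)\le n.
\end{align*}
Lemma~\ref{lem:equidistant} therefore provides words $z_1,\dots,z_q\in Q_n$, with $q\ge\Delta/3$, which vanish on the first $\ell$ coordinates and are at pairwise distance exactly $\Delta$.
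For $x\in X^{(w)}$ and $i\ne j$, the supports of $x+o$ and $z_i+z_j$ are disjoint, so
\[
 \dist(o,x+z_i+z_j)=w+\Delta=d.
\]
Lemma~\ref{lem:step}, applied to the translations by the $z_i$ with $Y=S_D(o)$, now gives
\[
 \rho(X^{(w)})\le\frac3\Delta\le\frac{60}{\varepsilon n}.
\]
By subadditivity of $\rho$ and \eqref{eq:choice-of-m}, we conclude that
\[
 \mathfrak m_{\{d\}}(f)\le\frac Tm+\frac{60K}{\varepsilon n}
 \le\frac{32kT+60K}{\varepsilon n}.\qedhere
\]
\end{proof}

\section{Broadcast rates and sharpness}\label{sec:index}

For a nonempty set $D\subseteq\{1,\dots,n\}$, let $G_{n,D}$ be the graph on $Q_n$ in which two distinct vertices are adjacent if and only if their distance is \emph{not} in $D$.
Thus the receiver at $x$ knows every message except $M_x$ and the messages indexed by $S_D(x)$.

\subsection{The polymatroid of an index code}

The next lemma is the standard entropy bound of \cite{BKL13}, written in terms of the unknown messages.

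\begin{lemma}\label{lem:entropy}
Let $\delta>0$.
If $\mathfrak m_D(f)\le\delta f(Q_n)$ for every polymatroid $f$ on $Q_n$, then $\beta(G_{n,D})\ge1/\delta$.
\end{lemma}

\begin{proof}
Let $\mathcal E:\Sigma^{Q_n}\to\Lambda$ be an index code, let $M$ be uniform in $\Sigma^{Q_n}$, and put $B=\mathcal E(M)$.
We measure Shannon entropy $H$ in units of $\log|\Sigma|$, and write $M_Y=(M_y)_{y\in Y}$.
Define
\[
 f(X)=H(B\mid M_{Q_n\setminus X})=H(B,M_{Q_n\setminus X})-|Q_n\setminus X|.
\]
The first expression shows that $f$ is nondecreasing and that $f(\emptyset)=0$.
The second shows that $f$ is submodular, because joint entropy is submodular and complementation exchanges unions with intersections.
Moreover, $f(Q_n)=H(B)\le\log|\Lambda|/\log|\Sigma|$.

Fix $x$, and let $Y=Q_n\setminus(S_D(x)\cup\{x\})$ be its set of neighbors.
The message $M_x$ is independent of $M_Y$ and is determined by $(B,M_Y)$.
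By the symmetry of conditional mutual information,
\begin{align*}
 f\bigl(x\mid S_D(x)\bigr)
 &=H(B\mid M_Y)-H(B\mid M_Y,M_x)\\
 &=H(M_x\mid M_Y)-H(M_x\mid M_Y,B)=1.
\end{align*}
Hence $1=\mathfrak m_D(f)\le\delta\log|\Lambda|/\log|\Sigma|$.
\end{proof}

\subsection{The independence number and the Lov\'asz number}

The following observations are well known.

\begin{lemma}\label{lem:theta}
If $D\subseteq(2n/3,n]$ is nonempty, then
\[
 \alpha(G_{n,D})=2,\qquad
 \vartheta(G_{n,D})\le\prod_{d\in D}\frac{2d}{2d-n}.
\]
\end{lemma}

\begin{proof}
The three distances between three points of $Q_n$ sum to at most $2n$, so they cannot all lie in $D$.
Since $D$ is nonempty, it follows that $\alpha(G_{n,D})=2$.

For $d\in D$, put $\lambda_d=2d/n-1>0$ and define the unit vectors
\[
 v_x^{(d)}=\frac1{\sqrt{1+\lambda_d}}
 \left(\sqrt{\lambda_d},\frac{(-1)^{x_1}}{\sqrt n},\dots,\frac{(-1)^{x_n}}{\sqrt n}\right).
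\]
If $\dist(x,y)=d$, then $v_x^{(d)}\perp v_y^{(d)}$.
Take $v_x=\bigotimes_{d\in D}v_x^{(d)}$ and $h=\bigotimes_{d\in D}(1,0,\dots,0)$.
Nonadjacent vertices receive orthogonal vectors, and for every $x$,
\[
 \langle h,v_x\rangle^{-2}=\prod_{d\in D}\frac{1+\lambda_d}{\lambda_d}
 =\prod_{d\in D}\frac{2d}{2d-n}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $N=2^n$.
In each case we take $G=G_{n,D}$ and apply Lemmas~\ref{lem:entropy} and~\ref{lem:theta}.

For (i), choose $0<\varepsilon<1/4$ with $(2-2\varepsilon)/(1-2\varepsilon)<2+\eta$.
Let $D=\{d\}$, where $d$ is the largest even integer not exceeding $(1-\varepsilon)n$.
For large $n$ we have $\alpha(G)=2$ and $\vartheta(G)\le2+\eta$, while Theorem~\ref{thm:FR}(i) gives $\beta(G)\ge n/C_\varepsilon$.

For (ii), take $D$ from Theorem~\ref{thm:FR}(ii) with $\varepsilon=1/4$.
Then $\alpha(G)=2$, the quantity $\vartheta(G)\le3^{|D|}$ is bounded in terms of $u$, and $\beta(G)\ge n^u/C_{1/4,u}$.

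For (iii), take $D=\Z\cap[3n/4,n]$.
Then $\alpha(G)=2$, and Theorem~\ref{thm:FR}(iii) gives $\beta(G)\ge N^{c_{1/4}}$.
\end{proof}

\subsection{Sharpness}

\begin{proposition}\label{prop:sharp}
Let $1\le d\le n$.
\begin{enumerate}[label=\textup{(\alph*)}]
 \item There is a nonzero polymatroid $f$ on $Q_n$ with $\mathfrak m_{\{d\}}(f)=f(Q_n)/(n+1)$.
 \item We have $\beta(G_{n,\{d\}})\le n+1$.
 Hence $\beta(G_{n,\{d\}})$ has order exactly $n$ in the range of Theorem~\ref{thm:FR}\textup{(i)}.
 \item Every graph $G$ with $\vartheta(G)\le2$ has $\beta(G)\le2$.
\end{enumerate}
\end{proposition}

\begin{proof}
For fixed $x$, the function $y\mapsto\dist(x,y)-d$ is the restriction to $Q_n$ of an affine function with integer coefficients.
It vanishes on $S_{\{d\}}(x)$ and equals $-d$ at $x$.

For (a), let $f(X)$ be the dimension of the real span of $\{(1,y):y\in X\}$.
Then $f(Q_n)=n+1$, and the preceding observation gives $f(x\mid S_{\{d\}}(x))=1$ for every $x$.

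For (b), take $\Sigma=\F_p$ with $p>n$ prime, and broadcast $\sum_yM_y\cdot(1,y)\in\F_p^{n+1}$.
From this vector the receiver at $x$ computes $\sum_yM_y(\dist(x,y)-d)$.
The only message unknown to this receiver that has a nonzero coefficient is $M_x$.

For (c), choose an optimal representation, with signs adjusted so that $\langle h,v_x\rangle\ge1/\sqrt2$ for all $x$.
If $x$ and $y$ are distinct and nonadjacent, Bessel's inequality forces $h=(v_x+v_y)/\sqrt2$.
Thus $v_x-h/\sqrt2$ and $v_y-h/\sqrt2$ are opposite nonzero vectors, and the complement of $G$ has no odd cycle.
The vertices of $G$ therefore split into two cliques, and it suffices to broadcast the sum of the messages in each.
\end{proof}

\section{Tracial recurrence and failure of the van der Corput property}\label{sec:tracial}

To transfer Theorem~\ref{thm:FR} to the integers, we use the following properties of Farhangi's sets.

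\begin{theorem}[{Farhangi \cite[Sections~2.1, 2.2 and~3]{Farhangi}}]\label{thm:Farhangi}
For every $s>2$ there are a set $R_s\subseteq\N$ which is not a van der Corput set, integers $n_j\to\infty$, even integers $d_j$ with $d_j/n_j\to1-1/s$, and injective maps $\Psi_j:Q_{n_j}\to\Z$ such that
\[
 |\Psi_j(x)-\Psi_j(y)|\in R_s\qquad\text{whenever }\dist(x,y)=d_j.
\]
\end{theorem}

In the notation of \cite{Farhangi}, the map $\Psi_j$ is $H_j\Phi_j$.

\begin{proposition}\label{prop:invariant}
Let $s>2$, and let $f$ be a bounded translation-invariant polymatroid on $\Z$.
Then the infimum of $f(0\mid F)$ over all finite sets $F\subseteq R_s\cup(-R_s)$ is zero.
\end{proposition}

\begin{proof}
The function $X\mapsto f(\Psi_jX)$ is a polymatroid on $Q_{n_j}$.
For large $j$, Theorem~\ref{thm:FR}(i) applies to it with $\varepsilon=1/(2s)$ and $d=d_j$.
Hence some $x\in Q_{n_j}$ satisfies
\[
 f\bigl(\Psi_j(x)\mid\Psi_jS_{\{d_j\}}(x)\bigr)\le\frac{C_\varepsilon}{n_j}\sup f.
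\]
By translation invariance, the left side equals $f(0\mid F_j)$, where
\[
 F_j=\Psi_jS_{\{d_j\}}(x)-\Psi_j(x)\subseteq R_s\cup(-R_s).
\]
Letting $j\to\infty$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tracial}]
Take $R=R_s$ for any $s>2$, and suppose that $\tau(a\,\Theta^r(a))=0$ for every $r\in R$.
This trace is the squared $L^2(\tau)$-norm of $a^{1/2}\Theta^r(a)^{1/2}$, so that product is zero.
The support projection $p$ of $a$ is therefore orthogonal to $\Theta^r(p)$, and hence also to $\Theta^{-r}(p)$, for every $r\in R$.

For a finite set $F\subseteq\Z$, put
\[
 p_F=\bigvee_{i\in F}\Theta^i(p),\qquad f(F)=\tau(p_F).
\]
Kaplansky's formula \cite[Chapter~V, \S1]{Takesaki} gives
$\tau(e\vee e')+\tau(e\wedge e')=\tau(e)+\tau(e')$ for all projections $e,e'\in\mathcal M$.
Since $p_{F\cup F'}=p_F\vee p_{F'}$ and $p_{F\cap F'}\le p_F\wedge p_{F'}$, the function $f$ is a polymatroid.
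It is translation invariant and bounded by $1$.

If $F\subseteq R\cup(-R)$, then $p\perp p_F$, so $f(0\mid F)=\tau(p)$.
Proposition~\ref{prop:invariant} forces $\tau(p)=0$.
As $\tau$ is faithful, this gives $a=0$, a contradiction.
\end{proof}

\begin{remark}
The trace cannot be replaced by an arbitrary invariant normal state.
Let $\sigma$ be a probability measure with $\sigma(\{0\})>0$ whose Fourier coefficients vanish on $R$.
On the algebra of bounded operators on $L^2(\sigma)$, let $\Theta$ be conjugation by the operator of multiplication by $e^{2\pi it}$.
The normalized indicator function of $\{0\}$ defines a $\Theta$-invariant vector state.
This state gives mass $\sigma(\{0\})$ to the projection $p$ onto the constant functions, although $p\,\Theta^r(p)=0$ for every $r\in R$.
\end{remark}

\section{Questions and future work}\label{sec:questions}

Theorem~\ref{thm:main} gives polynomial growth of $\beta$ when $\alpha$ is bounded, but only polylogarithmic growth when $\vartheta$ is bounded.
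Haviv's result for linear codes \cite{Haviv} suggests the following question.

\begin{question}
Are there constants $c,C>0$ and $N$-vertex graphs, for arbitrarily large $N$, with $\vartheta(G)\le C$ and $\beta(G)\ge N^c$?
\end{question}

Our constant in Theorem~\ref{thm:FR}(i) is doubly exponential in a power of $1/\varepsilon$, whereas the example in Proposition~\ref{prop:sharp}(a) does not depend on $\varepsilon$.

\begin{question}
For fixed $\varepsilon$ and all sufficiently large $n$, can $C_\varepsilon$ in Theorem~\ref{thm:FR}(i) be replaced by an absolute constant?
\end{question}

Finally, the recurrence property in Theorem~\ref{thm:tracial} implies measurable recurrence, as one sees by taking $\mathcal M$ commutative.

\begin{question}
Does every set of measurable recurrence have the recurrence property in Theorem~\ref{thm:tracial}?
\end{question}

\appendix
\section{Quadratic character sums and equidistant codes}\label{app:classical}

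\subsection{Quadratic character sums}

The following computation is standard in the theory of sequences; compare \cite{Gold}.

\begin{lemma}\label{lem:gold}
Let $m=2^r$, let $c_1,\dots,c_U\in\F_m$ be not all zero, and put
\[
 P(g)=\Tr\Bigl(\sum_{i=1}^Uc_i\,g^{2^i+1}\Bigr),
 \qquad W=\sum_{g\in\F_m}(-1)^{P(g)}.
\]
Then $W=0$ or $W=\pm\sqrt{2^jm}$ for some integer $0\le j\le2U$.
\end{lemma}

\begin{proof}
Let $v$ be the largest index with $c_v\ne0$.
The trace is invariant under squaring, so
\[
 P(g+h)+P(g)+P(h)
 =\Tr\Bigl(\sum_{i=1}^vc_i\bigl(g^{2^i}h+gh^{2^i}\bigr)\Bigr)
 =\Tr\bigl(g^{2^v}L(h)\bigr),
\]
where
\[
 L(h)=\sum_{i=1}^v\Bigl((c_ih)^{2^{v-i}}+c_i^{2^v}h^{2^{v+i}}\Bigr).
\]
The polynomial $L$ is additive and has degree exactly $2^{2v}$.
Its zero set $Z\subseteq\F_m$ is therefore an $\F_2$-subspace of size $2^j$, with $j\le2U$.
Since $g\mapsto g^{2^v}$ is a bijection and the trace form is nondegenerate,
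\[
 W^2=\sum_{h}(-1)^{P(h)}\sum_g(-1)^{\Tr(g^{2^v}L(h))}
 =m\sum_{h\in Z}(-1)^{P(h)}.
\]
The function $P$ is additive on $Z$, so the last sum is either $0$ or $2^j$.
\end{proof}

\subsection{Equidistant codes with a prescribed even distance}

We use two published results.
Paley \cite{Paley} proved that a Hadamard matrix of order $2(p+1)$ exists for every odd prime $p$.
(When $p\equiv3\pmod4$, one doubles his matrix of order $p+1$.)
Haselgrove \cite{Haselgrove} proved that every large odd integer $M$ is a sum of three primes, each equal to $(1/3+o(1))M$.

\begin{lemma}\label{lem:equidistant}
For every sufficiently large even integer $\Delta$, there are at least $\Delta/3$ words in $\{0,1\}^{2\Delta}$ whose pairwise distances all equal $\Delta$.
\end{lemma}

\begin{proof}
By the prime number theorem, there is an odd prime $p_1=(1/4+o(1))\Delta$.
Applying Haselgrove's theorem to the odd integer $\Delta-4-p_1$, we obtain
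\[
 \Delta=\sum_{i=1}^4(p_i+1),\qquad p_i=(1/4+o(1))\Delta,
\]
with every $p_i$ an odd prime.
The rows of a Hadamard matrix of order $2(p_i+1)$ give $2(p_i+1)$ binary words of length $2(p_i+1)$ at pairwise distance $p_i+1$.
Put $q=\min_i2(p_i+1)$, which is at least $\Delta/3$ for large $\Delta$.
For each $j\le q$, concatenate the $j$th words of the four codes.
The resulting $q$ words have length $2\Delta$ and pairwise distance $\Delta$.
\end{proof}

\end{document}
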